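# The sharp regularity threshold for the strong semiclassical limit of Wigner functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Athanassoulis and Paul proved that Wigner functions are approximated in $L^2$ by solutions of the Liouville equation when the potential has slightly more than two derivatives. We show that the threshold for this convergence is $3/2$ derivatives. If $V$ is bounded and Lipschitz and $\nabla V\in H^s_{\rm loc}$ with $s>1/2$, strong convergence holds for all $L^2$ data, with a logarithmic rate for regular data. For every $s<1/2$ and $d\ge2$, it fails for some $V\in C^{1,s}$ and a smooth datum. The proof also lowers the Champagnat–Jabin condition for well-posedness of Newton's equations from $H^{3/4}$ to $H^s$, $s>1/2$.

## 1. Introduction

Let $V\in W^{1,\infty}(\mathbb R^d)$ be real, $F=-\nabla V$, and $H_\varepsilon=-\frac{\varepsilon^2}2\Delta+V$. The Wigner function of a Hilbert–Schmidt operator $\varrho$ is
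$$W(x,v)=(2\pi)^{-d}\int \varrho\big(x+\tfrac{\varepsilon y}2,x-\tfrac{\varepsilon y}2\big)e^{-iv\cdot y}\,dy .$$
The evolution $\varrho\mapsto e^{-itH_\varepsilon/\varepsilon}\varrho\, e^{itH_\varepsilon/\varepsilon}$ induces a unitary group $U^\varepsilon_t$ on $L^2(\mathbb R^{2d})$. Its classical counterpart is the Liouville equation
$$\partial_t\rho+\operatorname{div}(b\rho)=0,\qquad b(x,v)=(v,F(x)).\tag{1.1}$$
We write $z=(x,v)$, and $B_R$ is the ball of radius $R$ in $\mathbb R^{2d}$. A *weak solution* is a distributional solution that is weakly continuous in time with values in $L^2_{\rm loc}$.

### Previous results

Improving on Pulvirenti [17], the main theorem of Athanassoulis and Paul [4, Theorem 1.2] gives
$$\|U_t^\varepsilon f-\rho(t)\|_2\le C_T\sqrt\varepsilon\,\|f\|_{H^1},\qquad \rho(0)=f.$$
Its hypotheses include $\int|\hat V|(1+|\xi|^2)\,d\xi<\infty$, so $V\in C^2$. The best later results at low regularity that I know of are the following.

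* Golse and Paul [13] obtained algebraic rates in weak metrics for $V\in C^{1,1}$.
* Strong estimates are known for some rougher potentials under extra conditions on the data [5], and for the Hartree equation with singular interactions when the classical solution is regular [8].
* For $V\in C^1$, weak limit points solve (1.1), by Lions and Paul [16]. Ambrosio, Figalli, Friesecke, Giannoulis and Paul [3], and Figalli, Ligabò and Paul [11], identified the weak limit for $\nabla V\in BV_{\rm loc}$, allowing also repulsive Coulomb terms. They give no rate.
* On the classical side, Champagnat and Jabin [7] constructed a unique measure-preserving flow for $F\in H^{3/4}\cap L^\infty$. They showed that their quantitative estimate needs at least half a derivative, and left the optimal exponent open. Whether (1.1) has non-Lagrangian solutions below $H^{3/4}$ is listed as open in [15, §1.5].

Thus the semiclassical convergence theorems for general data require a full derivative of the force.

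### New results

**Theorem A.** Let $d\ge1$, $\frac12<s\le1$, $V\in W^{1,\infty}(\mathbb R^d)$ and $\nabla V\in H^s_{\rm loc}$. For $f\in L^2(\mathbb R^{2d})$, equation (1.1) has a unique weak solution $\rho$ with $\rho(0)=f$. For every $T>0$:

1. $\sup_{0\le t\le T}\|U^\varepsilon_tf-\rho(t)\|_2\to0$ as $\varepsilon\to0$.
2. If $f$ is supported in $B_R$ and $0<a<2s$, then for $\varepsilon\le\frac12$
$$\sup_{0\le t\le T}\|U^\varepsilon_tf-\rho(t)\|_2\le C\min\left\{\frac{\|f\|_{H^1}+\|f\|_\infty}{|\log\varepsilon|^{a}},\ \frac{\|f\|_{H^1}}{|\log\varepsilon|^{a/d}}\right\},$$
with $C$ independent of $f$ and $\varepsilon$.

**Theorem B.** Let $d\ge2$ and $0<s<\frac12$. There are $V\in W^{1,\infty}\cap C^{1,s}(\mathbb R^d)$, a nonnegative $f\in C_c^\infty(\mathbb R^{2d})$ and $T>0$ such that
$$U^\varepsilon_Tf\rightharpoonup g\ \text{ weakly in }L^2,\qquad \|g\|_2<\|f\|_2 .$$
Hence $U_T^\varepsilon f$ does not converge strongly along any sequence $\varepsilon\to0$. For this $V$, bounded weak solutions of (1.1) are not unique.

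**Theorem C.** Let $F\in L^\infty\cap H^s_{\rm loc}(\mathbb R^d;\mathbb R^d)$ with $s>\frac12$, not necessarily a gradient. The flows of the mollified forces converge in $L^2_{\rm loc}$ to a measure-preserving flow $\Phi_t$ of $b$. For each $f\in L^2_{\rm loc}$, the only weak solution of (1.1) with datum $f$ is $f\circ\Phi_{-t}$.

Since $C^{0,s}\subset H^{s'}_{\rm loc}$ for $s'<s$, the threshold is sharp for $d\geq 2$ in both the Hölder and the Sobolev scale. Theorem A also gives a rate for every bounded force in $W^{1,p}_{\rm loc}$ with $1<p\le2$, because such a force lies in $H^s_{\rm loc}$ for $s<p/2$.

The endpoint $s=\frac12$ is not settled here. General $BV$ forces and Coulomb singularities are not covered. I do not claim that the rate is optimal, and for the potentials of [4] the algebraic rate given there is better.

### Method

Integration along straight lines gains half a derivative; this is velocity averaging [12]. Section 2 proves almost the same gain along curved trajectories, assuming only that *time integrals* of $\nabla F$ along nearby paths are bounded. Section 3 recovers that assumption by induction on the frequency. It yields a Lipschitz bound for $\Phi_\tau$ outside a set of measure much smaller than $\tau$. These exceptional sets can be summed over all dyadic time scales, which gives stability for (1.1) in Section 4.

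Several ideas are borrowed. Integrating the oscillations of a field along trajectories appears in [6, 7]. Lipschitz bounds outside small sets come from Crippa and De Lellis [10]. The dyadic splitting is modelled on the sewing lemma [14]. The counterexample activates one scale at a time, as in [1, 9]. Colombo, Hess-Childs and Rowan [9] found a threshold $1/2$ for *random* first-order fields, whereas Theorems A and C hold for every force in the class.

## 2. Averaging along curved trajectories

For an interval $I=[t_-,t_+]$, a $C^1$ function $Z$ and a continuous function $B$, put
$$\|Z\|_I=\sup_I|Z|+\int_I|\dot Z|\,dt,\qquad [B]_I=\sup_{J\subset I}\Big|\int_JB\,dt\Big|,$$
where $J$ ranges over intervals. Integration by parts gives
$$\int_IBZ\,dt=\Big(\int_IB\Big)Z(t_-)+\int_I\Big(\int_t^{t_+}B\Big)\dot Z(t)\,dt,\qquad\text{so}\quad \Big|\int_IBZ\,dt\Big|\le[B]_I\|Z\|_I.\tag{2.1}$$

In this section $F$ is smooth with bounded derivatives, and $|F|\le M$. Its flow $\Phi_t(z)=(X_z(t),\dot X_z(t))$ preserves Lebesgue measure. Fix
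$$0<\eta\le\tfrac12,\qquad\lambda\ge2,\qquad\lambda^{-1}\le\tau\le1,\qquad K=\lambda^\eta,\qquad w=K/\lambda .$$
For continuous $g$ on $\mathbb R^d$, define the lower semicontinuous function
$$\mathcal Mg(z)=\sup\Big\{\Big|\int_Jg(X_z(t)+Z(t))\,dt\Big|:\ J\subset[0,\tau],\ \|Z\|_J\le w\Big\}.$$
Let $\mathcal B$ be the space of real $g\in L^2(\mathbb R^d)$ with Fourier support in $\{\lambda\le|\xi|\le4\lambda\}$.

**Lemma 1.** Let $G\subset B_R$ be a Borel set on which $\mathcal M(\nabla F)\le1/(2\tau)$. Then for $g\in\mathcal B$,
$$\|\mathcal Mg\|_{L^2(G)}\le CK^{2d+5}(\tau/\lambda)^{1/2}\|g\|_2,\qquad C=C(d,\eta,M,R).$$

*Proof.* Write $\mathcal I_Jg(z)=\int_Jg(X_z(t))\,dt$. For $I\subset[0,\tau]$ set
$$\sigma_I(z)=\inf_{z'\in G}\|X_z-X_{z'}\|_I,\qquad\Omega_I(r)=\{\sigma_I<r\}.$$
These sets are bounded, contain $G$, and shrink as $I$ grows. By hypothesis,
$$[\nabla F(X_z)]_I\le 1/(2\tau)\qquad\text{for }z\in\Omega_I(w).\tag{2.2}$$
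Let $\ell_k=K^k/\lambda$ and $r_k=2^{-k}w$. We use only indices with $\ell_k\le\tau$, so $k\le1/\eta$. Let $N_k$ be the best constant in
$$\|\mathcal I_Jg\|_{L^2(\Omega_I(r_k))}\le N_k\|g\|_2\qquad(J\subset I\subset[0,\tau],\ |I|=\ell_k,\ g\in\mathcal B).$$

**Step 1: the smallest scale.** Let $|I|=1/\lambda$ and $z\in\Omega_I(w)$. For some $z'\in G$ and some $t\in I$ we have $|\dot X_z(t)-\dot X_{z'}(t)|\le K$. Thus $|\dot X_z|\le CK$ on $I$. Measure preservation and Minkowski's inequality give $N_0\le CK^{d/2}/\lambda$.

**Step 2: induction on scales.** We claim that
$$N_{k+1}^2\le CK\log(2K)\,N_k^2\qquad\text{if }\ell_{k+1}\le\tau/K.\tag{2.3}$$
Put $\ell=\ell_k$, fix $I$ of length $K\ell$, and let $\Omega=\Omega_I(r_k)$. If $J\subset I$ and $|J|\le\ell$, then $J$ lies in a subinterval of $I$ of length $\ell$. Hence $\|\mathcal I_Jg\|_{L^2(\Omega)}\le N_k\|g\|_2$. Apply this to the components of $\nabla g$, and use the identity in (2.1) and Minkowski's inequality. We obtain
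$$\Big\|\int_J\nabla g(X_z)\cdot\zeta\,dt\Big\|_{L^2(\Omega)}\le C\lambda\ell N_k\|g\|_2\tag{2.4}$$
whenever $\zeta(t,z)$ satisfies $|\zeta|\le2\ell$ and $|\dot\zeta|\le2$ on $J\times\Omega$.

Let $\omega=\chi(\sigma_I/r_k)$, where $0\le\chi\le1$ is a fixed Lipschitz function equal to $1$ on $[0,\frac12]$ and to $0$ on $[\frac34,\infty)$. Then $\omega$ is Lipschitz, has compact support in $\Omega$, and equals $1$ on $\Omega_I(r_{k+1})$.

For $t_0\in I$, define vector fields $D_i$ by $D_i(\psi\circ\Phi_{t_0})=(\partial_{v_i}\psi)\circ\Phi_{t_0}$. They are divergence free, because $\Phi_{t_0}$ preserves measure. The function $\zeta_i=D_iX_z(t)$ solves
$$\ddot\zeta_i=\nabla F(X_z)\zeta_i,\qquad\zeta_i(t_0)=0,\qquad\dot\zeta_i(t_0)=e_i.$$
For $z\in\Omega$, integration by parts and (2.2) give
$$\sup_I|\dot\zeta_i-e_i|\le\frac1{2\tau}\int_I|\dot\zeta_i|\le\frac1{2K}\sup_I|\dot\zeta_i|.$$
Therefore, on $I\times\Omega$,
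$$|\dot\zeta_i|\le2,\qquad|\zeta_i-(t-t_0)e_i|\le\ell,\qquad|D_i\omega|\le Cr_k^{-1}\|\zeta_i\|_I\le C\lambda\ell\quad\text{a.e.}\tag{2.5}$$

Cut an arbitrary $J\subset I$ into at most $2K$ consecutive intervals $J_m$ of length $\ell$, the last possibly shorter. Fix $m\ne n$ and let $t_0$ be the left endpoint of $J_n$. By (2.4) and (2.5),
$$\|D_i(\omega\,\mathcal I_{J_n}g)\|_2\le C\lambda\ell N_k\|g\|_2.\tag{2.6}$$
Write $g=\sum_i\partial_ih_i$ with $h_i=\partial_i\Delta^{-1}g\in\mathcal B$, so that $\|h_i\|_2\le\lambda^{-1}\|g\|_2$. Then
$$(m-n)\ell\;\mathcal I_{J_m}g=\sum_iD_i(\mathcal I_{J_m}h_i)-\sum_i\int_{J_m}\nabla h_i(X_z)\cdot\big(\zeta_i-(m-n)\ell e_i\big)dt .$$
By (2.4) and (2.5), the last sum has $L^2(\Omega)$ norm at most $C\ell N_k\|g\|_2$. Multiply the identity by $\omega\,\mathcal I_{J_n}g$ and integrate in $z$. Integrating the first sum by parts and using (2.6), we get
$$\Big|\int\omega\;\mathcal I_{J_m}g\;\mathcal I_{J_n}g\,dz\Big|\le\frac{CN_k^2\|g\|_2^2}{|m-n|}.$$
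Each diagonal term is at most $N_k^2\|g\|_2^2$. Summing over $m,n$ proves (2.3).

**Step 3: arbitrary intervals.** Since $k\le1/\eta$, Steps 1 and 2 give $N_k\le CK^{d/2+1}(\ell_k/\lambda)^{1/2}$ whenever $k=0$ or $\ell_k\le\tau/K$. If $1/\lambda\le|J|\le\tau$, there is such a $k$ with $\ell_k\le|J|\le K^2\ell_k$. Cutting $J$ into at most $2K^2$ pieces yields
$$\|\mathcal I_Jg\|_{L^2(G)}\le CK^{d/2+3}(|J|/\lambda)^{1/2}\|g\|_2.$$
For $|J|<1/\lambda$ we use the trivial bound $C|J|\,\|g\|_2$.

Let $\mathcal D_n$ be the partition of $[0,\tau]$ into $2^n$ equal intervals. Up to a null set, every subinterval is a disjoint union of dyadic intervals, with at most two from each $\mathcal D_n$. Hence
$$\mathcal I^*g(z):=[g(X_z)]_{[0,\tau]}\le2\sum_{n\ge0}\Big(\sum_{J\in\mathcal D_n}|\mathcal I_Jg(z)|^2\Big)^{1/2}.$$
The $n$th term has $L^2(G)$ norm at most $CK^{d/2+3}(\tau/\lambda)^{1/2}\|g\|_2$ if $2^n\le\lambda\tau$, and at most $C\tau2^{-n/2}\|g\|_2$ otherwise. Since $\log\lambda\le CK$,
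$$\|\mathcal I^*g\|_{L^2(G)}\le CK^{d/2+4}(\tau/\lambda)^{1/2}\|g\|_2.\tag{2.7}$$

**Step 4: nearby paths.** Write $g=g*\phi_\lambda$, where $\phi_\lambda=\lambda^d\phi(\lambda\,\cdot)$ and $\phi$ is a fixed Schwartz function. Then
$$g(X_z+Z)=\int g(X_z+y)\phi_\lambda(Z-y)\,dy.$$
If $\|Z\|_J\le w$, then $\|\phi_\lambda(Z-y)\|_J\le CK\lambda^d(1+|y|/w)^{-d-1}$. By (2.1),
$$\mathcal Mg\le CK\lambda^d\int(1+|y|/w)^{-d-1}\,\mathcal I^*\big(g(\cdot+y)\big)\,dy.$$
The weight has total mass $CK^{d+1}$, and $\mathcal B$ is translation invariant. The lemma follows from (2.7). ∎

## 3. A short-time Lipschitz estimate

In Propositions 2 and 3 we assume
$$F\in C_c^\infty,\qquad\|F\|_\infty\le M,\qquad\|F\|_{H^s}\le M',\qquad\tfrac12<s\le1,\qquad 2<\gamma<4s.\tag{3.1}$$
Constants depend on $F$ only through $M$ and $M'$.

**Proposition 2.** Given $R$, there are $\kappa\in(0,\frac14)$, $\tau_*\in(0,1)$ and $C$ with the following property. Put
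$$|(x,v)|_\tau=\tau^{\kappa-1}|x|+|v|.$$
For each $0<\tau\le\tau_*$ there is a Borel set $G\subset B_R$ with $|B_R\setminus G|\le C\tau^{1+\gamma}$ and
$$|\Phi_\tau z-\Phi_\tau z'|_\tau\le(1+31\tau^\kappa)|z-z'|_\tau\qquad(z,z'\in G).$$
The same holds for $\Phi_{-\tau}$, with another such set.

*Proof.* The last assertion follows from $\Phi_{-\tau}=\iota\Phi_\tau\iota$, where $\iota(x,v)=(x,-v)$.

The small parameters $\kappa,\eta$ will be chosen below. Let $P_\lambda$ be the Fourier multiplier with symbol $\vartheta(\xi/\lambda)$, where $\vartheta$ is smooth, real, even, equal to $1$ on $|\xi|\le1$ and supported in $|\xi|\le2$. Then $|P_\lambda F|\le C_0$ and $|\nabla P_\lambda F|\le C_0\lambda$. Set
$$A=\tau^{2\kappa-1},\qquad\lambda_j=\frac{2^jA}{2C_0\tau},\qquad F^j=P_{\lambda_j}F,\qquad g_j=F^{j+1}-F^j\qquad(j\ge0).$$
For small $\tau$ we have $A\tau\le\frac18$ and $\lambda_0\ge1/\tau\ge2$. The function $g_j$ has frequencies in $[\lambda_j,4\lambda_j]$, and $\|g_j\|_2\le C\lambda_j^{-s}$.

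Let $X^j_z$, $w_j=\lambda_j^{\eta-1}$ and $\mathcal M_j$ be the objects of Section 2 for the force $F^j$ and the frequency $\lambda_j$. Put $a_j=\frac12(1-2^{-\eta})2^{-j\eta}A$, so that $\sum_j a_j=A/2$. Define
$$G_0=B_R,\qquad G_{j+1}=\{z\in G_j:\ \lambda_j\mathcal M_jg_j+\mathcal M_j(\nabla g_j)\le a_j\},\qquad G=\bigcap_jG_j.$$

**Step 1: induction on the frequency.** We claim that
$$\mathcal M_j(\nabla F^j)\le A/2+\sum_{i<j}a_i\le A\qquad\text{on }G_j.\tag{3.2}$$
By (2.1), applied along the paths $X^j_z+\theta Z$ with $0\le\theta\le1$, the bound (3.2) implies
$$\Big|\int_0^t\big(F^j(X_z^j+Z)-F^j(X^j_z)\big)\Big|\le A\|Z\|_{[0,t]}\qquad\text{if }z\in G_j,\ \|Z\|_{[0,t]}\le w_j.\tag{3.3}$$
For $j=0$ both statements follow from $\tau\|\nabla F^0\|_\infty\le A/2$, and (3.3) needs no restriction on $Z$.

Assume (3.2) for $j$. Let $z\in G_{j+1}$ and $Z=X_z^{j+1}-X_z^j$. As long as $\|Z\|_{[0,t]}\le w_j$, we have
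$$\sup_{[0,t]}|\dot Z|\le\frac{a_j}{\lambda_j}+A\|Z\|_{[0,t]},\qquad\|Z\|_{[0,t]}\le2\tau\sup_{[0,t]}|\dot Z|.$$
It follows that
$$\sup_{[0,t]}|\dot Z|\le2a_j/\lambda_j,\qquad\|Z\|_{[0,t]}\le1/(4\lambda_j)\le w_j/4.\tag{3.4}$$
By continuity, (3.4) holds up to $t=\tau$. Since $w_{j+1}\le\frac34w_j$, every path admissible for $\mathcal M_{j+1}$ at $z$ is admissible for $\mathcal M_j$ at $z$. Thus
$$\mathcal M_{j+1}(\nabla F^{j+1})(z)\le\mathcal M_j(\nabla F^j)(z)+\mathcal M_j(\nabla g_j)(z),$$
which proves (3.2) for $j+1$.

**Step 2: the exceptional set.** By (3.2), Lemma 1 applies on $G_j$ to the components of $g_j$ and $\nabla g_j$. With $c=4d+10$, Chebyshev's inequality gives
$$|G_j\setminus G_{j+1}|\le C\tau A^{-2}\,2^{2j\eta}\lambda_j^{1-2s+c\eta}.$$
Because $s>\frac12$, we can take $(c+2)\eta<2s-1$ and sum over $j$:
$$|B_R\setminus G|\le C\tau^{3-4\kappa+(2-2\kappa)(2s-1-c\eta)}.$$
The exponent tends to $1+4s$ as $\kappa,\eta\to0$. Fix $\kappa,\eta$ so that it is at least $1+\gamma$.

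**Step 3: two trajectories.** Since $F$ is Lipschitz and $F^j\to F$ uniformly, $X^j_z\to X_z$ in $C^1([0,\tau])$. Summing (3.4) gives
$$|\dot X_z-\dot X^j_z|\le A/\lambda_j\qquad(z\in G).\tag{3.5}$$
Let $z\ne z'$ lie in $G$, and put $D=|x-x'|+\tau|v-v'|$. Let $j$ be the largest index with $3D<1/\lambda_j$, or $j=0$ if there is none. In both cases $1/\lambda_j\le6D$.

Put $Z=X^j_{z'}-X^j_z$. As long as (3.3) applies,
$$|\dot Z(t)-\dot Z(0)|\le A\|Z\|_{[0,t]},\qquad\|Z\|_{[0,t]}\le2D+\tfrac14\|Z\|_{[0,t]}.$$
Hence $\|Z\|_{[0,t]}\le3D$, and by continuity this holds up to $t=\tau$. With (3.5) we obtain, on $[0,\tau]$,
$$|\dot X_{z'}-\dot X_z-(v'-v)|\le15AD\le15\tau^\kappa|z-z'|_\tau .$$
Integrating in time gives
$$\tau^{\kappa-1}|X_{z'}(\tau)-X_z(\tau)|\le\tau^{\kappa-1}|x'-x|+16\tau^\kappa|z-z'|_\tau.$$
These two bounds prove the proposition. ∎

## 4. Stability for the Liouville equation

Write $S_t\phi=\phi\circ\Phi_{-t}$, and let $\langle\cdot,\cdot\rangle$ be the $L^2$ pairing.

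**Proposition 3.** Assume (3.1). Fix $R,T$ and put $R'=e^T(M+2R+1)+1$. Let $(p,\beta)$ be either $(\infty,\gamma)$ or $(2,\frac{\gamma-1}2)$. Suppose that $u$ is a weak solution of
$$\partial_tu+\operatorname{div}(bu)=\operatorname{div}E\tag{4.1}$$
with
$$\sup_{0\le t\le T}\|u(t)\|_{L^p(B_{R'})}\le1,\qquad\|E\|_{L^1((0,T)\times B_{R'})}<\delta\le\tfrac12 .$$
If $\phi$ is supported in $B_R$, $|\phi|\le1$ and $\operatorname{Lip}\phi\le\delta^{-1/8}$, then
$$|\langle u(t),S_t\phi\rangle-\langle u(0),\phi\rangle|\le C|\log\delta|^{-\beta}\qquad(0\le t\le T).$$

*Proof.* We may assume that $t>0$, that $\delta$ is small, and that $0\le\phi\le1$. Put
$$L=\delta^{-1/8},\qquad h=\delta^{1/2},\qquad Q(r)=\{M+|x|+|v|\le r\}.$$
The time-$t$ flow of any smooth force bounded by $M$ maps $Q(r)$ into $Q(e^{|t|}r)$. For $I=[t_-,t_+]$ define
$$e_I(\psi)=\langle u(t_+),S_{|I|}\psi\rangle-\langle u(t_-),\psi\rangle.$$
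We must bound $e_{[0,t]}(\phi)$.

**Step 1: splitting an interval.** Let $\tau\le\tau_*$. Let $0\le\psi\le1$ be supported in $Q(r)$ and $L'$-Lipschitz for $|\cdot|_\tau$, with $L'\ge L$. Take the set $G\subset B_{R'}$ given by Proposition 2 for $\Phi_{-\tau}$, and form the McShane extension
$$\psi^\sharp(z)=\max\Big\{0,\ \sup_{z'\in G}\big(S_\tau\psi(z')-(1+31\tau^\kappa)L'|z-z'|_\tau\big)\Big\}.$$
This function takes values in $[0,1]$ and equals $S_\tau\psi$ on $G$. It is $(1+31\tau^\kappa)L'$-Lipschitz for $|\cdot|_\tau$ and is supported in $Q(e^\tau r+1/L)$.

Provided all supports stay in $B_{R'}$, which we check in Step 2, we have
$$\|\psi^\sharp-S_\tau\psi\|_{p'}\le|B_{R'}\setminus G|^{1/p'}\le C\tau^{1+\beta},$$
where $p'$ is the conjugate exponent. The group property and measure preservation then give
$$e_{[t_-,t_+]}(\psi)=e_{[t_-,t_-+\tau]}(\psi)+e_{[t_-+\tau,t_+]}(\psi^\sharp)+O(\tau^{1+\beta}).\tag{4.2}$$

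**Step 2: iteration.** Let $n=\lceil t|\log\delta|\rceil$ and $\tau_0=t/n\le|\log\delta|^{-1}$. Apply (4.2) $n-1$ times with $\tau=\tau_0$. This cuts $[0,t]$ into $n$ equal intervals, each with its own test function. Then, as long as the intervals are longer than $2h$, bisect all of them using (4.2), with $\tau=\tau_0/2,\tau_0/4,\dots$.

Every $\tau$ used lies in $[h,\tau_*]$ and is used at most $T/\tau$ times. The errors in (4.2) therefore sum to at most
$$C\tau_0^\beta\le C|\log\delta|^{-\beta}.$$

Each test function arises from $\phi$ by at most $C|\log\delta|\le L$ operations $\sharp$. Hence the test function of an interval starting at $t_-$ is supported in $Q(e^{t_-}(M+2R+1))$. It remains supported in $B_{R'}$ when transported up to time $T$, as Step 1 required.

The norm $|\cdot|_\tau$ increases as $\tau$ decreases, so Lipschitz bounds pass from one level to the next. All Lipschitz constants are thus at most
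$$L\exp\Big(31n\tau_0^\kappa+31\sum_{k\geq 1}(2^{-k}\tau_0)^\kappa\Big)\le L\exp\big(C|\log\delta|^{1-\kappa}\big)\le\Lambda:=\delta^{-3/16}.$$
At the end we have intervals $I$ of length at most $2h$, with test functions satisfying $|\nabla_v\psi|\le\Lambda$ and $|\nabla_x\psi|\le\Lambda/h$.

**Step 3: the final intervals.** Let $F_h$ be a standard mollification of $F$ at scale $h$. Then $|F_h|\le M$, $|\nabla F_h|\le C/h$ and $\|F-F_h\|_2\le Ch^s$. By Gronwall's lemma, its flow $\Psi_\sigma$ is $C$-Lipschitz for the norm $|x|/h+|v|$ when $|\sigma|\le2h$.

For $\sigma\in I$ put $\psi_\sigma=\psi\circ\Psi_{t_--\sigma}$. Then $|\nabla_v\psi_\sigma|\le C\Lambda$, $|\nabla\psi_\sigma|\le C\Lambda/h$, and
$$\|(\partial_\sigma+b\cdot\nabla)\psi_\sigma\|_2=\|(F-F_h)\cdot\nabla_v\psi_\sigma\|_2\le C\Lambda h^s.$$
Duhamel's formula gives $\|\psi_{t_+}-S_{|I|}\psi\|_2\le C\Lambda h^s|I|$. Testing (4.1) with the compactly supported Lipschitz function $\psi_\sigma$ then yields
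$$|e_I(\psi)|\le C\Lambda\big(h^s|I|+h^{-1}\|E\|_{L^1(I\times B_{R'})}\big).$$
The sum over $I$ is at most $C\Lambda(h^s+\delta/h)\le C\delta^{1/16}$. ∎

### Proof of Theorem C

We may assume $s\le1$. Let $F^n$ be standard mollifications of $F$, with flows $\Phi_t^n$ and operators $S^n_t$. Proposition 3 involves the force only on $\{|x|\le R'\}$, and $R'$ does not depend on $M'$. After multiplication by a fixed cutoff, it therefore applies to $F^n$ uniformly in $n$.

For real $\phi\in C_c^\infty$, the function $u=S^m_t\phi$ solves (4.1) with force $F^n$ and $E=(0,(F^n-F^m)u)$. This source tends to $0$ in $L^1$ as $m,n\to\infty$. Hence
$$\|S_t^m\phi-S^n_t\phi\|_2^2=2\|\phi\|_2^2-2\langle S^m_t\phi,S^n_t\phi\rangle\to0,$$
uniformly for bounded $t$. Negative times follow by the symmetry $\iota$.

Taking $\phi$ equal to a coordinate function on a large ball shows that $\Phi^n_t$ converges in $L^2_{\rm loc}$, locally uniformly in $t$, to a map $\Phi_t$. This map preserves measure, and $S^n_t\to S_t$ strongly on $L^2$. In particular the group law holds almost everywhere. By measure preservation, $b^n\circ\Phi^n_t\to b\circ\Phi_t$ in $L^2_{\rm loc}$. So $\Phi_t$ solves the integral form of $\dot z=b(z)$, and $S_tf$ is a weak solution of (1.1).

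A solution of (4.1) with force $F$ also solves it with force $F^n$ and source $E+(0,(F^n-F)u)$. Letting $n\to\infty$ shows that **Proposition 3 holds for $F$ itself**.

Finally, let $u$ be any weak solution of (1.1). After normalising $u$, apply the proposition with $p=2$ and $E=0$, and let $\delta\to0$. We get $\langle u(t),S_t\phi\rangle=\langle u(0),\phi\rangle$ for all $\phi\in C_c^\infty$. Thus $u(t)=S_tu(0)$. ∎

## 5. The semiclassical limit

Let $k_\varepsilon(x)=(\pi\varepsilon)^{-d/2}e^{-|x|^2/\varepsilon}$ and $\Gamma(x,v)=k_\varepsilon(x)k_\varepsilon(v)$. As in [4, 11], we work with the Husimi function $\Gamma*W$.

**Lemma 4.** Let $V\in W^{1,\infty}$ and $F=-\nabla V\in H^s_{\rm loc}$, with $0<s\le1$. For real $\phi\in L^1\cap L^\infty$ and $\varepsilon\le1$, put $W(t)=U^\varepsilon_t(\Gamma*\phi)$ and $u=\Gamma*W$.

(a) $\|u(t)\|_\infty\le\|\phi\|_\infty$. If $\phi\ge0$, then $u\ge0$ and $\int u(t)=\int\phi$.

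(b) $u$ solves (4.1), with $\|E(t)\|_{L^1(B_r)}\le C_r\varepsilon^{s/2}\|\phi\|_2$ for all $r$ and $t$.

*Proof.* (a) This is standard. The function $\Gamma(\cdot-z)$ is the Wigner function of the projection $\Pi_z$ onto a Gaussian coherent state, and $\int\Pi_z\,dz=(2\pi\varepsilon)^d\,\mathrm{Id}$. So $\Gamma*\phi$ is the Wigner function of $\varrho=\int\phi(z)\Pi_z\,dz$, whose operator norm is at most $(2\pi\varepsilon)^d\|\phi\|_\infty$. The evolution preserves norm, positivity and trace. The claims follow from $u(t,z)=(2\pi\varepsilon)^{-d}\operatorname{tr}(\Pi_z\varrho(t))$.

(b) Write $\check W(x,y)=\int W(x,v)e^{iv\cdot y}dv$. The Wigner equation is
$$\partial_tW+v\cdot\nabla_xW+\operatorname{div}_v(\mathsf FW)=0,$$
where $\mathsf F$ multiplies $\check W$ by $\bar F(x,y)=\int_{-1/2}^{1/2}F(x+\theta\varepsilon y)\,d\theta$. Convolving with $\Gamma$ gives (4.1) with
$$E=(E_1,E_2)=\big(-\tfrac\varepsilon2\nabla_vu,\ \ Fu-\Gamma*(\mathsf FW)\big).$$
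Young's inequality gives $\|E_1\|_2\le C\sqrt\varepsilon\|W\|_2$. For the second component,
$$\check E_2(x,y)=e^{-\varepsilon|y|^2/4}\int k_\varepsilon(x-x')\big(F(x)-\bar F(x',y)\big)\check W(x',y)\,dx'.$$
For $|\theta|\le\frac12$ we have $k_\varepsilon(q+\theta\varepsilon y)\le2^{d/2}e^{\varepsilon|y|^2/4}k_{2\varepsilon}(q)$. The Cauchy–Schwarz and Jensen inequalities therefore give
$$|\check E_2(x,y)|^2\le m(x)^2\int k_\varepsilon(x-x')|\check W(x',y)|^2dx',$$
where
$$m(x)^2=2^{d/2}\int k_{2\varepsilon}(q)|F(x)-F(x-q)|^2dq .$$
Since $F\in L^\infty\cap H^s_{\rm loc}$, we have $\|m\|_{L^2(|x|\le r)}\le C_r\varepsilon^{s/2}$. Plancherel's theorem in $y$ and Cauchy–Schwarz in $x$ yield
$$\int_{|x|\le r}\|E_2(x,\cdot)\|_{L^2_v}\,dx\le C_r\varepsilon^{s/2}\|W\|_2.$$
As $\|W\|_2\le\|\phi\|_2$, this proves (b). ∎

### Proof of Theorem A

Existence and uniqueness of $\rho(t)=S_tf$ follow from Theorem C. Part 1 follows from part 2 by density, since $U_t^\varepsilon$ and $S_t$ are unitary.

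For part 2 we may assume that $f$ is real, $\varepsilon$ is small and $1<a<2s$. Put $\gamma=2a$, and suppose first that $\|f\|_{H^1}+\|f\|_\infty\le1$.

Let $\delta=C_1\varepsilon^{s/2}$ with $C_1$ large. Mollifying $f$ at scale $C\delta^{1/8}$ gives a function $\phi$ supported in $B_{R+1}$, with
$$|\phi|\le1,\qquad\operatorname{Lip}\phi\le\delta^{-1/8},\qquad\|\phi-f\|_2\le C\delta^{1/8},\qquad\|\Gamma*\phi-\phi\|_2\le C\sqrt\varepsilon.\tag{5.1}$$
Let $W,u$ be as in Lemma 4. Proposition 3 with $p=\infty$ gives
$$\langle u(t),S_t\phi\rangle\ge\|\Gamma*\phi\|_2^2-C|\log\delta|^{-\gamma}\ge\|\phi\|_2^2-C|\log\varepsilon|^{-\gamma}.$$
Convolution with $\Gamma$ is a Fourier multiplier with values in $[0,1]$, so $\|W-u\|_2^2\le\|W\|_2^2-\|u\|_2^2$. Hence, at time $t$,
$$\|W-u\|_2^2+\|u-S_t\phi\|_2^2\le\|W\|_2^2+\|\phi\|_2^2-2\langle u,S_t\phi\rangle\le C|\log\varepsilon|^{-\gamma}.$$
Together with (5.1) and unitarity, this proves the first bound in part 2.

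Now assume only $\|f\|_{H^1}\le1$. Choose $q>2$ with $1-2/q<1/d$, so that $\|f\|_q\le C$ by Sobolev's inequality. Truncating $f$ at the levels $\pm N$, $N\geq1$, changes it by at most $CN^{1-q/2}$ in $L^2$ and does not increase its $H^1$ norm. For any $a'<2s$ the error is therefore at most
$$C\big(N|\log\varepsilon|^{-a'}+N^{1-q/2}\big).$$
Take $N=|\log\varepsilon|^{2a'/q}$, with $a'$ and $q$ chosen so that $a'(1-2/q)\ge a/d$. This gives the second bound. ∎

## 6. Failure below the threshold

It suffices to prove Theorem B for $d=2$. For $d>2$, take $V$ independent of the other variables and tensorise the datum. The quantum evolution acts on the extra factor by free transport.

Fix $0<s<\frac12$ and put $\alpha=(1-2s)/4$. Let $\chi\in C_c^\infty(-1,1)$ equal $1$ on $[-\frac12,\frac12]$. For $\lambda\ge1$ and $c,\theta\in\mathbb R$, define
$$\tau=\lambda^{-2\alpha},\qquad q(x)=\frac{x_1-c}\tau,\qquad\varphi(x)=x_2+\frac\tau2q(x)^2,$$
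$$V_{\lambda,c,\theta}(x)=\lambda^{-1-s}\chi(q(x))\cos(\lambda\varphi(x)+\theta).$$
This potential is supported in the strip $|x_1-c|<\tau$. Since $\lambda\tau\ge1$,
$$|\nabla^kV_{\lambda,c,\theta}|\le C\lambda^{k-1-s}\qquad(k=0,1,2).\tag{6.1}$$
Note that $\lambda^{-s}(\tau/\lambda)^{1/2}=\lambda^{\alpha-1}$.

**Lemma 5.** Let $\lambda$ be large. Suppose a particle enters the strip from the left with velocity $v$, where $|v-e_1|\le\frac15$, along the line $x_2=y+m(x_1-c)$, $m=v_2/v_1$. Then it leaves on the right with the same speed, and
$$v_2^{\rm out}=v_2+\frac{\sqrt{2\pi}}{v_1}\lambda^{\alpha-1}\sin\Big(\lambda\big(y-\tfrac12\tau m^2\big)+\theta+\tfrac\pi4\Big)+O(\lambda^{-1}),$$
uniformly in $v,y,c,\theta$.

*Proof.* Let $I$ be the time interval of length $3\tau$ starting at entry. Let $X$ be the trajectory and $X^0$ the free trajectory with the same entry data. By (6.1), $\frac34\le\dot X_1\le2$ on $I$, so both trajectories cross the strip during $I$. The speed is restored by conservation of energy. Moreover,
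$$\frac{d^2}{dt^2}\varphi(X)=\frac{\dot X_1^2}\tau+O(\lambda^{-s})\ge\frac1{2\tau}.$$
Van der Corput's lemma [18, Ch. VIII] states that $|\int_Je^{i\psi}|\le C\mu^{-1/2}$ if $\psi''\ge\mu>0$ on the interval $J$. Hence
$$[e^{i\lambda\varphi(X)}]_I\le C(\tau/\lambda)^{1/2}.\tag{6.2}$$

The force has the form $\lambda^{-s}\operatorname{Re}(B(q)e^{i\lambda\varphi})$, with $B$ uniformly bounded in $C^1$. Also $\|q(X)\|_I+\|q(X^0)\|_I\le C$. By (2.1) and (6.2), $|\dot X-v|\le C\lambda^{\alpha-1}$, and so $\|X-X^0\|_I\le C\lambda^{-1-\alpha}$. As $\|\cdot\|_I$ is submultiplicative, it follows that
$$\lambda\|\varphi(X)-\varphi(X^0)\|_I+\|\chi(q(X))-\chi(q(X^0))\|_I\le C\lambda^{-\alpha}.\tag{6.3}$$

The change in $v_2$ is
$$v_2^{\rm out}-v_2=\lambda^{-s}\operatorname{Im}\int_I\chi(q(X))e^{i\lambda\varphi(X)+i\theta}dt.$$
By (2.1), (6.2) and (6.3), replacing $X$ by $X^0$ costs $O(\lambda^{\alpha-1}\lambda^{-\alpha})=O(\lambda^{-1})$. Along $X^0$ the integral equals
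$$\frac\tau{v_1}e^{i\lambda(y-\tau m^2/2)+i\theta}\int\chi(q)e^{i\lambda\tau(q+m)^2/2}dq.$$
Since $|m|\le\frac14$, we have $\chi=1$ near the stationary point. The last integral is therefore $\sqrt{2\pi/(\lambda\tau)}\,e^{i\pi/4}+O((\lambda\tau)^{-1})$, and the formula follows. ∎

The deflection $\lambda^{\alpha-1}$ is much larger than the wavelength $\lambda^{-1}$. We use this to amplify small separations through a sequence of strips.

### Proof of Theorem B

**Step 1: the potential.** For $j\ge j_0$, with $j_0$ large, let $\lambda_j=2^j$. Choose independently $c_j$ uniform on the middle third of $[\frac1{j+1},\frac1j]$ and $\theta_j$ uniform on $[0,2\pi]$. Put
$$V=\sum_{j\ge j_0}V_{\lambda_j,c_j,\theta_j},\qquad V^n=\sum_{j_0\le j\le n}V_{\lambda_j,c_j,\theta_j}.$$
The strips are disjoint and lie in $\{0<x_1<1\}$. By (6.1), $V\in W^{1,\infty}\cap C^{1,s}$, the forces $F^n=-\nabla V^n$ converge uniformly to $F$, and all these forces are bounded by $1/200$. Let $\Phi_t^n$ be the flow of $F^n$, and take $T=4$.

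**Step 2: separation of pairs.** Put $r_j=\lambda_j^{-1+\alpha/2}$. Let $\mathcal R_n$ fix $x$ and rotate $v$ by the angle $2r_{n+1}$. Let
$$\mathcal K=\{|x+2e_1|\le\tfrac1{10},\ |v-e_1|\le\tfrac1{50}\},\qquad\mathcal K'=\{|x-2e_1|\le\tfrac12,\ |v-e_1|\le\tfrac1{10}\}.$$
Fix $z\in\mathcal K$ and follow $z$ and $z'=\mathcal R_nz$ under $\Phi^n$. Their velocities stay within $\frac1{10}$ of $e_1$. They cross the strips $n,n-1,\dots,j_0$ in this order and lie in $\mathcal K'$ at time $T$. Between strips their speeds are equal. Initially $|v_2-v_2'|\ge r_{n+1}$.

Condition on $(c_i,\theta_i)_{i>j}$. This determines the two lines and the two velocities entering strip $j$. Suppose that these velocities satisfy $|v_2-v_2'|\ge r_{j+1}$. We claim that the conditional probability satisfies
$$\mathbb P\big(|v_2^{\rm out}-v_2'^{\,\rm out}|<r_j\big)\le C\lambda_j^{-\alpha/6}.\tag{6.4}$$

Since the speeds are equal, the slopes satisfy $|m-m'|\ge r_{j+1}/2$. Let $\omega$ be the difference of the two phases in Lemma 5. It does not depend on $\theta_j$, and it is an affine function of $c_j$ with slope $\lambda_j(m-m')$. So $\omega$ is uniform on an interval of length at least
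$$\frac{\lambda_jr_{j+1}}{6j(j+1)}\ge\pi.$$
Hence $|\sin\omega|\ge\lambda_j^{-\alpha/6}$, except with probability $C\lambda_j^{-\alpha/6}$.

Fix such a $c_j$. The difference of the two main terms in Lemma 5 is $A\sin(\theta_j+\theta_*)$, where $A$ and $\theta_*$ do not depend on $\theta_j$, and
$$A\ge\lambda_j^{\alpha-1}|\sin\omega|\ge\lambda_j^{-1+5\alpha/6}.$$
The event in (6.4) forces this sinusoid into a fixed interval of length $2r_j+C/\lambda_j\le Cr_j$. That has probability at most $C(r_j/A)^{1/2}\le C\lambda_j^{-\alpha/6}$, which proves (6.4).

For large $j_0$, the bounds (6.4) sum to at most $\frac12$. So with probability at least $\frac12$, the values of $v_2$ at $\Phi^n_Tz$ and $\Phi^n_T\mathcal R_nz$ differ by at least $r_{j_0}$.

**Step 3: loss of norm.** Choose $0\le f^*\in C_c^\infty$, supported in $\{|x-2e_1|<1,\ |v-e_1|<\frac15\}$, with $f^*=1+v_2$ on $\mathcal K'$. Set
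$$\Theta_n=\|f^*\circ\Phi_T^n-f^*\circ\Phi^n_T\circ\mathcal R_n\|_2^2.$$
These random variables are uniformly bounded, and Step 2 gives $\mathbb E\,\Theta_n\ge\frac12r_{j_0}^2|\mathcal K|$. By the reverse Fatou lemma, some realisation has $\limsup_n\Theta_n>0$. Fix it.

Composition with $\mathcal R_n$ is unitary and tends strongly to the identity. Therefore $f^*\circ\Phi^n_T$ does not converge in $L^2$. Put $f=f^*\circ\iota$. Then $S^n_Tf=f^*\circ\Phi_T^n\circ\iota$ does not converge in $L^2$ either.

Every integral curve of $b$ starting in $\operatorname{supp}f$ has $\dot X_1\le-\frac34$ on $[0,T]$. The force is smooth for $x_1>0$ and vanishes for $x_1\le0$, so the curve is unique. Call it $\Phi_t(z)$. By Arzelà–Ascoli, $\Phi^n_T\to\Phi_T$ pointwise on $\operatorname{supp}f$. Thus $S^n_Tf$ converges weakly in $L^2$ to the density $g$ of $(\Phi_T)_\#(f\,dz)$. Since $\|S_T^nf\|_2=\|f\|_2$ and the convergence is not strong,
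$$\|g\|_2<\|f\|_2.$$

**Step 4: the quantum limit.** Let $u^\varepsilon(t)=\Gamma*U^\varepsilon_t(\Gamma*f)$. Lemma 4 applies because $F\in H^{s/2}_{\rm loc}$. The family $u^\varepsilon$ is bounded in $L^2$ and equicontinuous in time as distributions. So every sequence $\varepsilon\to0$ has a subsequence along which $u^\varepsilon(t)\rightharpoonup u(t)$ for all $t\in[0,T]$.

The limit $u$ is a bounded nonnegative weak solution of (1.1), with $u(0)=f$ and $\int u(t)\le\int f$. Since $|b|\le C(1+|z|)$, testing with expanding cutoffs shows that its mass is constant.

We now use the superposition principle [2, §3]. It states that if a narrowly continuous family of finite nonnegative measures $\mu_t$ solves $\partial_t\mu+\operatorname{div}(b\mu)=0$ and $\int_0^T\!\int|b|(1+|z|)^{-1}d\mu_t\,dt<\infty$, then the $\mu_t$ are the time marginals of a measure concentrated on integral curves of $b$. By the uniqueness of the curves in Step 3, $u(T)=g$. Hence $u^\varepsilon(T)\rightharpoonup g$. Convolution with $\Gamma$ is self-adjoint and tends strongly to the identity, so $U^\varepsilon_Tf\rightharpoonup g$ as well.

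Finally, $u(T-t)\circ\iota$ is a bounded weak solution with datum $g\circ\iota$, and its norm at time $T$ is $\|f\|_2$. Any weak limit point of $S^n_t(g\circ\iota)$ is a bounded weak solution with the same datum and norm at most $\|g\|_2$. These two solutions differ. ∎
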